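# Minimal actions of simply laced quantum groups on injective factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simply connected compact simple Lie group of type $A$, $D$ or $E$, and let $q^{-2}\geq4$ be a prime power. We prove that the $q$-deformation $G_q$ acts minimally on an injective factor. For product type actions, minimality is obstructed by the Poisson boundary of the dual of $G_q$. We overcome this by gluing copies of the boundary along a finite building. A local-to-global argument shows that the result is a semisimple module category, and the action is obtained from its endofunctors.

## 1 Introduction

Which compact quantum groups act minimally on an injective factor? Here an action is *minimal* if it is faithful and its fixed point algebra has trivial relative commutant. For a compact group, a suitable infinite tensor product of adjoint actions will do. Ueda [Ued99] constructed minimal actions of quantum groups by means of free products, and he singled out the existence of injective examples beyond the Kac case as the main question of the subject [Ued02]. Vaes [Vae05] proved that coamenability is necessary, and that it is sufficient in the Kac case. The deformations $G_q$ are coamenable but not of Kac type, so they form the basic test case.

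The boundary theory of discrete quantum groups grew out of this question. Izumi [Izu02] identified the relative commutant of a product type action with the Poisson boundary of a random walk on the dual. For $G_q$ this boundary is the quantum flag manifold [Izu02, INT06, Tom07], so these actions are never minimal. Neshveyev and Yamashita [NY17] recast the Poisson boundary as a tensor category, and Jordans [Jor16] did the same for the Martin boundary and for convergence to it. In that language a boundary is the category $\operatorname{Rep}(G_q)$ enlarged by new morphisms. This is our starting point, because such enlargements can be glued together.

**Theorem 1.1.** *Let $G$ be a simply connected compact simple Lie group of type $A_n$, $D_n$, $E_6$, $E_7$ or $E_8$. Let $Q\geq4$ be a prime power and $q=Q^{-1/2}$. Then $G_q$ acts minimally on an injective factor, and the fixed point algebra is the hyperfinite $\mathrm{II}_1$ factor.*

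The idea is as follows. For $\mathrm{SU}_q(2)$, the boundary adds to the fundamental representation a projection of trace $q$. The total trace is $q+q^{-1}=(Q+1)q$, so there is room for exactly $Q+1$ orthogonal copies of this projection. This is also the number of chambers in a panel of a building over $\mathbb F_Q$. We take one copy of the boundary for each chamber and impose orthogonality in each panel.

The main difficulty is to show that these relations do not collapse the category. For $\mathrm U(n)$ we construct an explicit model. For types $D$ and $E$ we show that all obstructions lie in Levi subgroups of rank at most three, and these are of type $A$. In particular, no presentation of $\operatorname{Rep}(G_q)$ is needed in types $D$ and $E$.

In rank one the problem is tied to hyperfinite subfactors with Temperley–Lieb standard invariant [Vae05]. These are known at special indices, see for example [Bis94, Kit26]. Our module category is then a star with $Q+1$ infinite rays, which falls under the classification in [DCY15]. The model for $\mathrm U(n)$ is in the spirit of [BLM90]. Module categories in positive characteristic were obtained from affine buildings of type $A$ in [Jon20, McG22]. We know of no published minimal action of $G_q$, $q\neq1$, on an injective factor for a simple simply laced $G$ of rank at least two. We do not treat the remaining Lie types or other values of $q$. Vaes expects a negative answer for some $q$ already in rank one.

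Section 2 contains preliminaries. In Section 3 we glue the boundaries and determine the resulting category. Its endofunctors are constructed in Section 4, and Theorem 1.1 is proved in Section 5.

## 2 Preliminaries

Throughout, $Q$ is a prime power, $q=Q^{-1/2}$ and $\mathbb F=\mathbb F_Q$.

### 2.1 The $q$-deformations

We follow the conventions of [NT13]. Let $G$ be a compact connected Lie group whose commutator subgroup is simply connected and simply laced. Let $P$ be the weight lattice of a maximal torus $T$, and let $\alpha_i$, $i\in I$, be the simple roots. For $\nu\in P$ write
$$\langle\nu,i\rangle:=\langle\nu,\alpha_i^\vee\rangle,\qquad \ell(\nu):=\sum_{\alpha>0}\langle\nu,\alpha^\vee\rangle .$$

For $J\subset I$ let $L_J\supset T$ be the Levi subgroup. Let $\mathcal C_J$ be the category of finite dimensional unitary representations of its $q$-deformation. Put $\mathcal C:=\mathcal C_I$ and $\mathcal T:=\mathcal C_\emptyset$. Restriction functors are suppressed, and tensor and module categories are treated as strict.

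A weight $\nu$ also denotes a one-dimensional object of $\mathcal T$. It is a *character* in $\mathcal C_J$ if $\langle\nu,j\rangle=0$ for all $j\in J$. We write $V_\lambda\in\mathcal C$ for the irreducible object of highest weight $\lambda$, and $p_\lambda$ for the projection onto its highest weight line.

A *doublet* is a two-dimensional irreducible object $D$ of $\mathcal C_i$. It has a standard orthonormal basis $e_+,e_-$, and $p$ denotes the projection onto $e_+$. Any two doublets differ by a character. The one-dimensional subobject of a product of two doublets is spanned by
$$r:=q\,e_-\otimes e_+-e_+\otimes e_- .\tag{2.1}$$

Define a faithful trace on $\mathcal T$ by $\operatorname{Tr}(\varphi):=\sum_\nu q^{\ell(\nu)}\operatorname{trace}(\varphi|_{V(\nu)})$, where $V(\nu)$ is the weight space. For $V\in\mathcal C$ it agrees with the left trace $\operatorname{Tr}_V(\varphi)=R_V^*(\iota\otimes\varphi)R_V$ given by a standard solution of the conjugate equations. Put $d_V:=\operatorname{Tr}(\iota_V)$ and $d_\lambda:=d_{V_\lambda}$.

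By a $*$-category we mean a $\mathbb C$-linear category with an involution and finite orthogonal direct sums. For a set $\mathcal V$, the category of finite dimensional $\mathcal V$-graded Hilbert spaces is denoted by $\operatorname{Hilb}(\mathcal V)$, and its simple objects by $\delta_x$.

### 2.2 The Poisson boundary

The categorical Poisson boundary of $\mathcal C$ is the restriction functor $\mathcal C\to\mathcal T$. We need two of its properties, and only for $G=\mathrm U(n)$. Let $\omega_s=\varepsilon_1+\dots+\varepsilon_s$ and $p_i:=p_{\omega_i}$.

**Lemma 2.1.** *Let $J\subset I$. The morphisms of $\mathcal C_J$ between objects of $\mathcal C$ are generated, as a $*$-category, by the morphisms of $\mathcal C$ and the projections $\iota_W\otimes p_i$ with $W\in\mathcal C$ and $i\notin J$.*

*Proof.* The generated category is closed under $\iota_W\otimes\cdot$. Suppose it contains $p_\lambda$. One of the two braidings maps the range of $\iota_W\otimes p_\lambda$ onto the range of $p_\lambda\otimes\iota_W$. Taking range projections, the category contains $p_\lambda\otimes\iota_W$. Hence it contains $p_\lambda\otimes p_i$ and $p_{\lambda+\omega_i}$ for $i\notin J$. So it contains $p_\lambda$ for every dominant character $\lambda$ of $L_J$.

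By [Sto03, Thm. 2.5, Rem. 2.6], the space $\operatorname{Hom}_{\mathcal C_J}(\mathbb 1,V)$ is spanned by the vectors $S(\iota\otimes p_\lambda)R_{V_\lambda}$, with such $\lambda$ and $S\in\operatorname{Hom}_{\mathcal C}(\bar V_\lambda\otimes V_\lambda,V)$. Frobenius reciprocity finishes the proof. ⊠

Let $\mathbb E\colon\operatorname{Hom}_{\mathcal T}(V,V')\to\operatorname{Hom}_{\mathcal C}(V,V')$ be the $\operatorname{Tr}$-preserving conditional expectation. It commutes with $\iota_W\otimes\cdot$, because left partial traces preserve morphisms of $\mathcal C$. Let $h_\lambda$ be the multiple of the lowest weight projection of $\bar V_\lambda$ for which $\mathbb E(h_\lambda)=1$. The *Poisson integral* (cf. [Izu02, INT06]) is
$$\Theta_\lambda(\varphi):=\mathbb E(\varphi\otimes h_\lambda)\in\operatorname{Hom}_{\mathcal C}(V\otimes\bar V_\lambda,V'\otimes\bar V_\lambda).$$
It is completely positive and commutes with $\iota_W\otimes\cdot$. It sends a morphism $S$ of $\mathcal C$ to $S\otimes\iota$, and it satisfies $\operatorname{Tr}\circ\,\Theta_\lambda=d_\lambda\operatorname{Tr}$.

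**Lemma 2.2.** *For regular dominant $\lambda$, let $\Pi_\lambda$ be the projection onto $\bar V_{\lambda-\omega_i}\subset V_{\omega_i}\otimes\bar V_\lambda$. Then $\Theta_\lambda(p_i)\geq\Pi_\lambda$, and $d_\lambda^{-1}\operatorname{Tr}(\Theta_\lambda(p_i)-\Pi_\lambda)\to0$ as all $\langle\lambda,j\rangle\to\infty$.*

*Proof.* The weights in the range of $(1-p_i)\otimes h_\lambda$ lie strictly below $\omega_i-\lambda$, which is the lowest weight of $\bar V_{\lambda-\omega_i}$. Hence $\Pi_\lambda\Theta_\lambda(1-p_i)=0$, and the inequality follows. The normalized trace equals $q^{\ell(\omega_i)}-d_{\lambda-\omega_i}/d_\lambda$, which tends to zero by the quantum Weyl dimension formula. ⊠

### 2.3 Buildings

Let $\mathbf G$ be the split reductive group over $\mathbb F$ with the root datum of $G$. Fix a pinning, with Borel subgroup $\mathbf B$ and standard parabolic subgroups $\mathbf P_J$.

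The elements of $\Delta:=\mathbf G(\mathbb F)/\mathbf B(\mathbb F)$ are called *chambers*. A *$J$-residue*, of *rank* $|J|$, is a fibre of $\Delta\to\mathbf G(\mathbb F)/\mathbf P_J(\mathbb F)$. It is a copy of the building of $L_J$. Residues of rank one are called *panels* and have $Q+1$ chambers. A *gallery* is a sequence of chambers in which consecutive ones share a panel. We use Tits' theorem that every closed gallery in a residue can be contracted by homotopies inside subresidues of rank at most two [Ron89, Ch. 4].

**Notation 2.3.** Let $R$ be a $J$-residue. The *cone* $\mathcal V_R$ consists of the pairs $[f,\lambda]$ with $f\in R$, $\lambda\in P$ and $\langle\lambda,j\rangle\geq0$ for $j\in J$. We identify $[f,\lambda]$ and $[g,\lambda]$ whenever $f,g$ share a $j$-panel and $\langle\lambda,j\rangle=0$. We call $[f,\lambda]$ a *vertex* of *type* $\lambda$. Put $\mathcal V:=\mathcal V_\Delta$ and $o:=[f,0]$.

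## 3 Gluing boundaries along a building

### 3.1 Frames

**Definition 3.1.** Let $R$ be a $J$-residue and $\mathcal N$ a $*$-category. A *frame* on $R$ in $\mathcal N$ consists of

- $*$-functors $E_f\colon\mathcal T\to\mathcal N$ for $f\in R$;
- unitaries $\tau_{fg}(Y)\colon E_g(Y)\to E_f(Y)$, natural in $Y\in\mathcal C_i$, for $f,g$ in a common $i$-panel of $R$.

These must satisfy two conditions.

**(F1)** If $K\subset J$ and $Y\in\mathcal C_K$, the product of the $\tau(Y)$ along any closed gallery in a $K$-residue is $1$.

**(F2)** If $\pi\ni f$ is an $i$-panel, $W\in\mathcal C_i$ and $D\in\mathcal C_i$ is a doublet, then the projections $\tau_{fg}E_g(\iota_W\otimes p)\tau_{gf}$, $g\in\pi$, on $E_f(W\otimes D)$ are mutually orthogonal with sum $1$.

By Tits' theorem it suffices to check (F1) for $|K|\leq2$. We mostly suppress $\tau$. Then, as $f$ varies in a $K$-residue, $E_f$ does not depend on $f$ on objects and morphisms of $\mathcal C_K$.

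**Notation 3.2.** Let $\mathcal M_R$ be the $*$-category generated by a frame on $R$ with no further relations, and put $\mathcal M:=\mathcal M_\Delta$. Its objects are the finite direct sums of the $E_f(Y)$. It is a left $\mathcal C_J$-module category with
$$W\otimes E_f(Y)=E_f(W\otimes Y),\qquad S\otimes E_f(\varphi)=E_f(S\otimes\varphi),\qquad \iota_W\otimes\tau(Y)=\tau(W\otimes Y).$$
For $R'\subset R$ there is a canonical $\mathcal C_J$-module functor $\mathcal M_{R'}\to\mathcal M_R$. For a vertex $x=[f,\lambda]$ put $m_x:=E_f(\lambda)$, which is well defined by (F1). We call $R$ *good* if the functor
$$\Psi\colon\operatorname{Hilb}(\mathcal V_R)\to\mathcal M_R,\qquad\delta_x\mapsto m_x,$$
is a unitary equivalence.

**Theorem 3.3.** *If $G$ is semisimple, simply connected and simply laced, then every residue of $\Delta$ is good. In particular, $\mathcal M$ is a semisimple $\mathcal C$-module C$^*$-category with simple objects $m_x$, $x\in\mathcal V$.*

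The proof occupies the next two subsections.

### 3.2 The unitary groups

Let $G=\mathrm U(n)$. Let $X$ be the vector representation with basis $e_1,\dots,e_n$, and put $\Lambda^s:=V_{\omega_s}$. The subobject $\Lambda^2\subset X\otimes X$ is spanned by the vectors $q\,e_l\otimes e_j-e_j\otimes e_l$, $j<l$.

Chambers are complete flags $f_0\subset\dots\subset f_n$ in $\mathbb F^n$. A vertex $x=[f,\lambda]$ is the same as the decreasing filtration $x^a:=f_{\#\{j:\lambda_j\geq a\}}$, $a\in\mathbb Z$.

Suppose $x^a\subset z^a$ for all $a$. The inclusions induce a nilpotent operator $t$ of degree $-1$ on $z/x:=\bigoplus_a z^a/x^a$. Filtrations between $x$ and $z$ correspond to graded $t$-stable subspaces. We call $z/x$ *split* if $t=0$, that is, if $z^a\subset x^{a-1}$ for all $a$. In that case there is a flag $g$ with $x=[g,\lambda]$ and $z=[g,\lambda+\kappa]$, where $\kappa$ is a weight of $\Lambda^{\dim z/x}$. If $\dim y/x=1$ we write $x\to y$, and we call the degree of $y/x$ the *level* of this edge.

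Define an endofunctor of $\mathcal N:=\operatorname{Hilb}(\mathcal V)$ by $F\delta_x:=\bigoplus_{x\to y}\delta_y$. The paths of length $s$ from $x$ to $z$ form an orthonormal basis of $\operatorname{Hom}(\delta_z,F^s\delta_x)$.

We define a projection $e\in\operatorname{End}(F^2)$ on each of these spaces. If $z/x$ is not split, put $e=0$. If it is split, there are $Q+1$ paths when the two levels agree and two paths otherwise. Let $e$ project onto the unit vector whose coefficient at a path with successive levels $a,b$ is
$$(Q+1)^{-1/2}\ \text{ if }a\geq b,\qquad -Q^{1/2}(Q+1)^{-1/2}\ \text{ if }a<b.\tag{3.1}$$

**Lemma 3.4.** *There is a unitary $\mathcal C$-module structure on $\mathcal N$ in which $X$ acts as $F$ and $e$ is the projection onto $\Lambda^2$. Moreover $\Lambda^s\otimes\delta_x=\bigoplus_z\delta_z$, where $z$ runs over the vertices with $z/x$ split of dimension $s$.*

*Proof.* Let $e',e''$ be $e$ acting on the first two and on the last two steps of the paths of length three from $x$ to $z$. We check the Hecke relation
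$$e'e''e'-\theta e'=e''e'e''-\theta e'',\qquad\theta=Q/(Q+1)^2=(q+q^{-1})^{-2},$$
according to the rank of $t$ on $z/x$.

If $t$ has rank two, there is only one path and $e'=e''=0$.

If $t$ has rank one, then $e'$ is a rank one projection supported on the flags whose plane is $\ker t$. Likewise $e''$ is a rank one projection supported on the flags whose line is $\operatorname{im}t$. The supports share exactly one flag, and its levels have the form $a-1,b,a$. Exactly one of $a-1\geq b$ and $b\geq a$ holds. So by (3.1) the squared inner product of the two unit vectors is $\theta$, and both sides vanish.

Suppose $t=0$. Consider the unipotent radical of the stabilizer of the subspaces $\bigoplus_{b\geq a}z^b/x^b$. Paths correspond to its orbits on all complete flags in $z/x$. An orbit has $Q^{\mathrm{inv}}$ elements, where $\mathrm{inv}$ counts the pairs of steps in which the lower level comes first. Identify a path with $(-1)^{\mathrm{inv}}$ times the normalized indicator function of its orbit. Then $e'$ and $e''$ become the operators of averaging over the line and over the plane of a flag. These satisfy the relation, which is that of the Iwahori–Hecke algebra of $\mathrm{GL}_3(\mathbb F)$.

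The antisymmetrizer on $F^s$ projects onto the joint range of the $s-1$ copies of $e$. If $z/x$ is split, this range is spanned by the function $(-Q^{1/2})^{\mathrm{inv}}$.

If $z/x$ is not split, the range is zero. Otherwise, take a nonzero vector in it. Among the paths in its support choose a shortest nonsplit segment $y_0\to\dots\to y_k$. Then $k\geq3$, and by minimality the image of $t$ on $y_k/y_0$ is the line $y_1/y_0$. By (3.1), the path stays in the support if we replace $y_1$ by another vertex between $y_0$ and $y_2$. So the image of $t$ also equals a different line, a contradiction.

In particular the antisymmetrizer on $F^{n+1}$ vanishes, and the one on $F^n$ gives the invertible functor that shifts filtrations. By quantum Schur–Weyl duality [Jim86], the polynomial representations act on $\mathcal N$. Since the determinant acts invertibly, this action extends to $\mathcal C$. ⊠

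**Lemma 3.5.** *There is a frame on $\Delta$ in $\mathcal N$ with $E_f(\nu)\neq0$ for all $f$ and $\nu$.*

*Proof.* We start with two observations. By Lemma 3.4, tensoring with $\Lambda^s$ adds a weight of $\Lambda^s$ to the type. Embedding $V_\mu$ in a product of exterior powers shows that the constituents of $V_\mu\otimes\delta_o$ have type at most $\mu$. The vertex $[f,\lambda]$ occurs in the product for $\lambda$, whose other summands $V_\mu$ have $\mu<\lambda$. Hence
$$\delta_{[f,\lambda]}\subset V_\lambda\otimes\delta_o .$$

Next suppose that $y$ has type $\omega_i$ and $\delta_{[f,\lambda]}\subset V_{\lambda-\omega_i}\otimes\delta_y$. Then $[f,\lambda]$ is reached from $y$ by split steps, each of which adds a highest weight $\omega_s$. Such a step has the form $[g,\mu]\mapsto[g,\mu+\omega_s]$, so it keeps every subspace already in the filtration. Hence $y=[f,\omega_i]$.

Fix $f$ and choose isometries $\xi_\lambda\colon\delta_o\to\bar V_\lambda\otimes\delta_{[f,\lambda]}$. For $V,V'\in\mathcal C$ and $\varphi\in\operatorname{Hom}_{\mathcal T}(V,V')$ put
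$$\sigma_f(\varphi):=\lim_\lambda\,(\iota\otimes\xi_\lambda^*)(\Theta_\lambda(\varphi)\otimes\iota)(\iota\otimes\xi_\lambda)\colon V\otimes\delta_o\to V'\otimes\delta_o .$$
The limit is taken along a free ultrafilter on the multiples of a regular dominant weight. The map $\sigma_f$ is completely positive and commutes with $\iota_W\otimes\cdot$. It extends $S\mapsto S\otimes\iota$ on $\mathcal C$, and $\operatorname{Tr}_V\circ\,\sigma_f=\operatorname{Tr}$.

We compute $\sigma_f(p_i)$. By Lemma 2.2 and faithfulness of $\operatorname{Tr}_V$, we may replace $\Theta_\lambda(p_i)$ by $\Pi_\lambda$. The resulting morphism factors through $\bar V_{\lambda-\omega_i}\otimes\delta_{[f,\lambda]}$. By the second observation, $\sigma_f(p_i)$ is therefore a multiple of the projection onto $\delta_{[f,\omega_i]}\subset\Lambda^i\otimes\delta_o$.

The summands of $\Lambda^i\otimes\delta_o$ are indexed by a Grassmannian with $q^{-\ell(\omega_i)}d_{\omega_i}$ points. They are permuted transitively by $\mathrm{GL}_n(\mathbb F)$, so each has trace $q^{\ell(\omega_i)}=\operatorname{Tr}(p_i)$. Thus $\sigma_f(p_i)$ is exactly the projection onto $\delta_{[f,\omega_i]}$.

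It follows that every $\iota_W\otimes p_i$ lies in the multiplicative domain of $\sigma_f$. By Lemma 2.1, $\sigma_f$ is a $*$-functor, and it is faithful because it preserves traces.

Let $\pi$ be an $i$-panel. For $j\neq i$ the projection $\sigma_f(p_j)$ does not depend on $f\in\pi$. By Lemma 2.1 the functors $\sigma_f$, $f\in\pi$, agree on morphisms of $\mathcal C_i$. Let $\hat p$ be the projection onto the top doublet of $\Lambda^i$. Then $\sigma_f(\hat p)$ dominates the $Q+1$ orthogonal projections $\sigma_g(p_i)$, $g\in\pi$. Since $\operatorname{Tr}(\hat p)=(1+Q)\operatorname{Tr}(p_i)$, we get
$$\sigma_f(\iota_W\otimes\hat p)=\sum_{g\in\pi}\sigma_g(\iota_W\otimes p_i)\qquad(W\in\mathcal C).\tag{3.2}$$

Every object of $\mathcal C_K$ embeds in an object of $\mathcal C$. Hence $\sigma_f$ extends to a faithful functor $E_f\colon\mathcal T\to\mathcal N$. The identity morphisms of the objects $V\otimes\delta_o$ extend uniquely to natural unitaries $\tau_{fg}$, and uniqueness gives (F1). Cutting (3.2) down by projections of $\mathcal C_i$ gives (F2). ⊠

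**Proposition 3.6.** *For $G=\mathrm U(n)$ the building $\Delta$ is good.*

*Proof.* We work in $\mathcal M$. Let $x=[f,\lambda]$, and let $R$ be the residue of all $g$ with $x=[g,\lambda]$. Let $J$ be its type. For $g\in R$, let $P_g(\kappa)$ be the projection on $\Lambda^s\otimes m_x=E_g(\Lambda^s\otimes\lambda)$ given by the weight $\kappa$ of $\Lambda^s$.

If $j\in J$ and $\langle\kappa,j\rangle=-1$, then (F2) writes $P_g(\kappa)$ as the orthogonal sum of the $P_h(s_j\kappa)$, where $h\neq g$ runs over the $j$-panel of $g$. Write $\kappa=w\kappa^+$ with $\kappa^+$ dominant for $J$ and $w$ of minimal length in the Weyl group of $L_J$. By iteration, $P_f(\kappa)$ is the sum of the $P_g(\kappa^+)$ over the chambers $g$ at Weyl distance $w$ from $f$. Summing over $\kappa$ and using the Bruhat decomposition of $R$, we obtain
$$\Lambda^s\otimes m_x=\bigoplus_z m_z\qquad(z/x\text{ split of dimension }s).\tag{3.3}$$

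For $s=1$ the embeddings are $u_{xy}:=E_g(e_j\otimes\iota)$, where $x=[g,\lambda]$ and $y=[g,\lambda+\varepsilon_j]$. They do not depend on $g$. Indeed, the possible $g$ form a $K$-residue for which $e_j\otimes\iota$ is a morphism of $\mathcal C_K$. So we have a unitary $\Psi F\cong X\otimes\Psi(\cdot)$.

We claim that this unitary carries $e$ to the projection onto $\Lambda^2$. Let $z=[g,\lambda+\varepsilon_j+\varepsilon_l]$ with $j<l$ and $x=[g,\lambda]$. The summand $m_z$ of $\Lambda^2\otimes m_x$ is embedded in $X\otimes X\otimes m_x$ by
$$(1+q^2)^{-1/2}E_g\big((q\,e_l\otimes e_j-e_j\otimes e_l)\otimes\iota\big).$$
If $\lambda_j>\lambda_l$, the two terms are the two paths from $x$ to $z$, with the coefficients (3.1). If $\lambda_j=\lambda_l$, then $l=j+1$, and the embedding does not change as $g$ varies in its $j$-panel. Decomposing it by (F2), we find that each of the $Q+1$ paths has coefficient $q(1+q^2)^{-1/2}=(Q+1)^{-1/2}$. Together with (3.3) this proves the claim.

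Thus $\Psi$ is a $\mathcal C$-module functor. It is faithful, since $m_x\neq0$ by Lemma 3.5. Antisymmetrizing the path $o\to[f,\omega_1]\to\dots\to[f,\omega_i]$ shows that $E_f(p_i)$ lies in its image. By Lemma 2.1 the image contains $E_f(\varphi)$ for every morphism $\varphi$ of $\mathcal T$ between objects of $\mathcal C$.

These morphisms generate the full subcategory of $\mathcal M$ on the objects $V\otimes m_o$, because each $\tau(Y)$ is a compression of some $\tau(V)$ with $V\in\mathcal C$. Every object of $\mathcal N$ embeds in some $V\otimes\delta_o$, and every object of $\mathcal M$ in some $V\otimes m_o$. Hence $\Psi$ is an equivalence. ⊠

### 3.3 From rank three to arbitrary rank

From now on $G$ is semisimple. Enumerate $P$ so that $\mu$ precedes $\nu$ whenever $|\mu|<|\nu|$, or $|\mu|=|\nu|$ and $\ell(\mu)>\ell(\nu)$.

**Lemma 3.7.** *(i) Every residue of rank at most three is good.*

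*(ii) Let $\pi\ni f$ be an $i$-panel and $\langle\nu,i\rangle<0$. In $\mathcal M_\pi$, the object $E_f(\nu)$ is a direct sum of objects $E_g(\mu)$ with $\mu\in\nu+\mathbb Z\alpha_i$ and $0\leq\langle\mu,i\rangle\leq-\langle\nu,i\rangle$. All these $\mu$ precede $\nu$.*

*Proof.* Let $R$ be a $J$-residue. The category $\mathcal M_R$ is a direct sum over the cosets of the root lattice of $L_J$ in $P$. Restriction to the commutator subgroup of $L_J$ identifies the presentation of each summand with that of a summand for this subgroup, and every summand arises in this way. So goodness depends only on the commutator subgroup. A simply laced Dynkin diagram with at most three vertices has components of type $A$. Hence we may replace $L_J$ by a product of unitary groups.

For a product of two groups we have $\mathcal M_{R'\times R''}\simeq\mathcal M_{R'}\boxtimes\mathcal M_{R''}$. In one direction, the product of two frames is a frame. In the other, the morphisms between the objects $(V'\boxtimes V'')\otimes m_o$ are generated by the $E_{(f',f'')}(\varphi'\boxtimes\iota)$ and the $E_{(f',f'')}(\iota\boxtimes\varphi'')$. The former depend only on $f'$ and the latter only on $f''$. They satisfy the relations of the two factors. They also commute, since both can be computed in the chamber $(f',f'')$. Now (i) follows from Proposition 3.6.

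For (ii) we may take the group $\mathrm U(2)$. Then $E_f(\nu)\subset V_{s_i\nu}\otimes m_o$, and the constituents of this object have type at most $s_i\nu$. ⊠

*Proof of Theorem 3.3.* For an initial segment $\Sigma\subset P$, let $\mathcal M_S[\Sigma]$ be the full subcategory of $\mathcal M_S$ on the objects $E_f(\nu)$ with $f\in S$ and $\nu\in\Sigma$. By Lemma 3.7(ii), each of them is a direct sum of objects $m_x$ with $x\in\mathcal V_S$ of type in $\Sigma$.

A *$\Sigma$-frame* on a $J$-residue $R$ in $\mathcal N$ is a family of $*$-functors $H_S\colon\mathcal M_S[\Sigma]\to\mathcal N$, indexed by the residues $S\subset R$ of rank at most two and compatible with the canonical functors. A $P$-frame amounts to a frame, since all relations of Definition 3.1 can be checked in rank at most two. By Tits' theorem, a $\Sigma$-frame has a well-defined value at every vertex of $\mathcal V_R$ of type in $\Sigma$. We prove the following.

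**(a)** Any family of unitaries between the values of two $\Sigma$-frames extends uniquely to a unitary isomorphism of $\Sigma$-frames.

**(b)** Let $\nu$ be the first weight after $\Sigma$, and put $\Sigma':=\Sigma\cup\{\nu\}$. Every $\Sigma$-frame extends to a $\Sigma'$-frame, with arbitrarily prescribed values at the vertices of type $\nu$.

Statement (a) is proved by induction on $\Sigma$. Put $J_-:=\{i\in J:\langle\nu,i\rangle<0\}$. Call a residue *active* if its type meets $J_-$, and *passive* otherwise. Lemma 3.7 describes the passage from $\Sigma$ to $\Sigma'$.

- If $S$ is active, each new object is a direct sum of old ones. So a functor on $\mathcal M_S[\Sigma]$ extends to $\mathcal M_S[\Sigma']$, and isomorphisms of functors extend uniquely.
- If $S$ is passive of rank at most two, the new objects are simple and disjoint from the old ones. The new morphisms are generated by the $\tau_{fg}(\nu)$ for $j$-panels with $\langle\nu,j\rangle=0$, subject only to (F1).

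Suppose $J_-=\emptyset$. An extension to $\Sigma'$ then consists of objects $H(f,\nu)$ and unitaries $\tau_{fg}(\nu)$ satisfying (F1) in rank at most two. By Tits' theorem this is equivalent to one object for each vertex of type $\nu$. This gives (b) and the induction step for (a).

Suppose $J_-\neq\emptyset$, so that there are no new vertices. Let $\mathcal P_k$ be the poset of subsets $K\subset J$ that meet $J_-$ and have $|K|\leq k$. The map $K\mapsto K\cap J_-$ is a deformation retraction of $\mathcal P_k$ onto the face poset of the $(k-1)$-skeleton of a simplex. Hence $\mathcal P_2$ is connected and $\mathcal P_3$ is simply connected.

For (a), the isomorphism on $\Sigma$ extends uniquely on every active residue of rank at most two. These extensions agree at $E_f(\nu)$ because $\mathcal P_2$ is connected. They also intertwine the new morphisms of the passive residues, since every $\tau_{fg}(\nu)$ lies in an active residue of rank two. This completes the proof of (a) for all $R$.

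We record a consequence. If $S$ is good, there are functors on $\mathcal M_S[\Sigma]$ with any prescribed values at the vertices. By (a), every $\Sigma$-frame on $S$ therefore comes from such a functor. This applies to all $S$ of rank three.

For (b), we thus have functors $H_S$ on $\mathcal M_S[\Sigma]$ for all $S\subset R$ of rank at most three. Extend those with $S$ active to $\mathcal M_S[\Sigma']$. For active $S'\subset S$ the two extensions are canonically isomorphic on $\mathcal M_{S'}[\Sigma']$, and these isomorphisms are transitive. For fixed $f$, the objects $H_S(E_f(\nu))$ therefore form a local system on $\mathcal P_3$. It is trivial, so we can identify them all with one object $H(f,\nu)$. The extensions on active residues are now compatible.

Let $S$ be passive of type $K$ with $|K|\leq2$. Choose $i\in J_-$ and define $H_S$ by restriction from the residue of type $K\cup\{i\}$ containing $S$. This does not depend on $i$. Indeed, on a generator $\tau_{fg}(\nu)$ of a $j$-panel, the choices $i$ and $i'$ both agree with the functor of the residue of type $\{j,i,i'\}$. So all the functors are compatible, and (b) holds.

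By (b) there is a frame in $\operatorname{Hilb}(\mathcal V_R)$ with value $\delta_x$ at each $x$. It defines a functor $\Xi\colon\mathcal M_R\to\operatorname{Hilb}(\mathcal V_R)$ with $\Xi\Psi\cong\mathrm{id}$. By (a), also $\Psi\Xi\cong\mathrm{id}$. ⊠

### 3.4 Dimensions

For $x\in\mathcal V$ of type $\lambda$ put $d_x:=q^{\ell(\lambda)}$. Extend $m_x\mapsto d_x$ additively to a function $d$ on the objects of $\mathcal M$. Since $\Delta$ is finite and $\ell$ is positive on nonzero dominant weights,
$$\sum_{x\in\mathcal V}d_x^2<\infty.\tag{3.4}$$

**Lemma 3.8.** *We have $d(E_f(\nu))=q^{\ell(\nu)}$ for all $\nu\in P$. Hence $d(V\otimes m)=d_V\,d(m)$ for $V\in\mathcal C$.*

*Proof.* Let $\pi$ be an $i$-panel, and define $d_\pi$ on $\mathcal M_\pi$ by the same formula on simple objects. Let $D$ be a doublet with weights $\kappa_\pm$. Then
$$d_\pi(D\otimes m_x)=(q^{\ell(\kappa_+)}+q^{\ell(\kappa_-)})\,d_\pi(m_x).$$
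This is clear if the type $\lambda$ of $x$ satisfies $\langle\lambda,i\rangle>0$. If $\langle\lambda,i\rangle=0$, it follows from (F2) and $q^{\ell(\kappa_-)}=Q\,q^{\ell(\kappa_+)}$.

Now $D\otimes E_f(\nu-\kappa_-)=E_f(\nu+\alpha_i)\oplus E_f(\nu)$. So descending induction on $\langle\nu,i\rangle$ gives $d_\pi(E_f(\nu))=q^{\ell(\nu)}$. The formula in $\mathcal M$ follows from Lemma 3.7(ii) by induction along the enumeration of $P$. ⊠

## 4 Translation functors

Right tensoring by $U$ is a module endofunctor of each copy of $\mathcal T$. We show that these functors can be glued, after twisting by a character of $\mathbb F^\times$.

**Theorem 4.1.** *Let $Q\geq4$. For every $U\in\mathcal C$ there is a $*$-functor $\Phi_U\colon\mathcal M\to\mathcal M$ that commutes with the action of $\mathcal C$ and satisfies $\Phi_U\circ E_f=E_f(\,\cdot\otimes U)$ for all $f\in\Delta$.*

### 4.1 Twists

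**Definition 4.2.** A *twist* on a residue $R$ is an object $U\in\mathcal T$ together with unitaries $\gamma_{fg}\colon E_g(U)\to E_f(U)$ in $\mathcal M_\pi$, for all panels $\pi\subset R$ and $f,g\in\pi$. These must satisfy two conditions.

**(T1)** For every residue $S\subset R$ of rank at most two, the product of the $\gamma$ along any closed gallery in $S$ is $1$ in $\mathcal M_S$.

**(T2)** For every $i$-panel $\pi\ni f$ and doublet $D\in\mathcal C_i$, the projections $(\iota_D\otimes\gamma_{fg})E_g(p\otimes\iota_U)(\iota_D\otimes\gamma_{gf})$, $g\in\pi$, are mutually orthogonal with sum $1$.

A *morphism* of twists is a morphism $\varphi$ of $\mathcal T$ with $E_f(\varphi)\gamma_{fg}=\gamma'_{fg}E_g(\varphi)$.

For a twist, the functors $E_f(\,\cdot\otimes U)$ and the unitaries $\iota_Y\otimes\gamma_{fg}$ form a frame. So we obtain a module endofunctor $\Phi_U$ of every $\mathcal M_S$, $S\subset R$. These endofunctors are compatible with the canonical functors.

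Twists are closed under direct sums and subobjects. They have the associative product $U*U':=(U\otimes U',\Phi_{U'}(\gamma))$. A morphism of twists induces a natural transformation between the associated functors, so tensor products of morphisms are again morphisms.

Fix a nontrivial character $\chi$ of $\mathbb F^\times$ with $\chi(-1)=1$. This is possible because $Q\geq4$. Fix also representatives $g_f\in\mathbf G(\mathbb F)$ of the chambers.

Let $R$ be a $J$-residue with $|J|\leq2$. Call $U\in\mathcal C_J$ *elementary* if it is a character, or if it restricts to the vector representation of one simple factor of the commutator subgroup of $L_J$. Every irreducible object of $\mathcal C_J$ is contained in a tensor product of elementary ones.

Let $\varepsilon_1,\dots,\varepsilon_n$ be the weights of an elementary $U$, in descending order. Let $\mathbf P_J(\mathbb F)$ act on $\mathbb F^n$ by the corresponding representation, with the standard basis $\mathbf e_j$ given by the pinning. Choose $f_*\in R$ and put $h_f:=g_{f_*}^{-1}g_f$. Each $f\in R$ then gives a basis $(h_f\mathbf e_j)_j$ of $\mathbb F^n$.

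As in (3.3), we have $U\otimes m_o=\bigoplus_x m_x$, where $x$ runs over the lines of $\mathbb F^n$. Choose a vector $v_x$ spanning $x$. The summand $E_f(\varepsilon_j)$ consists of those $m_x$ for which the last nonzero coordinate of $v_x$ in the basis of $f$ is the $j$-th. Let $c(f,x)$ be the value of $\chi$ on this coordinate. Let $c_f$ act on $m_x$ by $c(f,x)$, and put
$$\gamma_{fg}:=c_f^*c_g.\tag{4.1}$$
This does not depend on the choices of $v_x$ and $f_*$.

**Lemma 4.3.** *Let $\pi\subset R$ be an $i$-panel and $f,g\in\pi$. Then (4.1) is the image in $\mathcal M_R$ of the direct sum of the unitaries (4.1) defined in $\mathcal M_\pi$ for the constituents of $U$ in $\mathcal C_i$.*

*Proof.* Take $f_*\in\pi$. A constituent $U'$ is a character $\varepsilon_j$ or a doublet with weights $\varepsilon_j,\varepsilon_{j+1}$. It corresponds to a $\mathbf P_i(\mathbb F)$-subquotient of $\mathbb F^n$. If $m_x\subset E_f(U')$, then $v_x$ has a nonzero image in this subquotient, and this image determines $c(h,x)$ for all $h\in\pi$. For a doublet, $m_x\subset E_h(\varepsilon_j)$ exactly when the image spans the line of $h$. So the two definitions agree on every $m_x$. ⊠

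### 4.2 Rank one

**Proposition 4.4.** *Let $\pi$ be an $i$-panel. The objects of $\mathcal C_i$ can be made into twists on $\pi$ such that*

*(i) elementary objects carry the structure (4.1);*

*(ii) all morphisms of $\mathcal C_i$ are morphisms of twists;*

*(iii) the flip $U*U'\to U'\otimes U$ is a morphism of twists.*

*Proof.* Replacing $g_f$ by $g_fb$, with $b\in\mathbf B(\mathbb F)$, multiplies $c_f$ by $\chi(\kappa(b))^{-1}$ on $E_f(\kappa)$. This change commutes with morphisms of $\mathcal T$ and with products of twists. So we may assume that all $h_f$ lie in the root subgroup $\mathrm{SL}_2(\mathbb F)$.

A character $\zeta$ then has $\gamma=\tau$, and $\Phi_\zeta$ only shifts weights. The obvious identifications of $\zeta*\zeta'$, $\zeta*D$ and $D*\zeta$ with elementary objects are therefore compatible with (4.1). So it suffices to study one doublet $D$.

Put $v_f:=h_f\mathbf e_1$. Then $c_f=\sum_gc(f,g)E_g(p)$, where $c(f,f)=1$ and $c(f,g)=\chi(\det(v_f,v_g))$ for $f\neq g$. Since $\chi(-1)=1$, we have $c(f,g)=c(g,f)$.

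Consider the isometries $a_g:=E_g(e_-\otimes e_+)$ into $D\otimes D\otimes m_o$. They have a common domain, and by (F2)
$$1=\sum_g\big(E_g(p\otimes p)+a_ga_g^*\big)$$
is an orthogonal decomposition. The morphism $E_f(r)$ does not depend on $f$, so (2.1) and (F2) give $E_f(r)=q\sum_ga_g$. Hence $E_f(e_+\otimes e_-)=-q\sum_{g\neq f}a_g$. Put
$$b_f:=(\iota\otimes c_f)E_f(e_+\otimes e_-)=-q\sum_{g\neq f}c(f,g)\,a_g .$$

For $f\neq f'$, the ratio $\det(v_{f'},v_g)/\det(v_f,v_g)$ runs once through $\mathbb F^\times$ as $g$ runs over $\pi\setminus\{f,f'\}$. Since $\chi\neq1$, the $b_f$ are orthonormal, as for Paley's conference matrices. So the projections
$$P_g:=(\iota\otimes c_g)E_g(p\otimes\iota)(\iota\otimes c_g)^*=E_g(p\otimes p)+b_gb_g^*$$
are mutually orthogonal with sum $1$. This is (T2), and (T1) is clear. Thus $D$ is a twist.

Applying $\Phi_D$ to $\gamma_{fg}=\sum_h\overline{c(f,h)}\,c(g,h)\,\tau_{fh}E_h(p)\tau_{hg}$ gives
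$$\Phi_D(\gamma_{fg})=C_f^*C_g,\qquad C_f:=\Big(\sum_hc(f,h)P_h\Big)(\iota\otimes c_f).$$
Let $r'=q\,e_+\otimes e_--e_-\otimes e_+$ be the flip of $r$. Expanding $a_f$ in the basis $(b_g)$, we find
$$(\iota\otimes c_f)E_f(r')=q\,b_f-a_f=q\,b_f+q\sum_{g\neq f}\overline{c(g,f)}\,b_g .$$
By the symmetry of $c$ it follows that $C_fE_f(r')=q\sum_gb_g$, which does not depend on $f$. So $r'$ is a morphism of twists from a character to $D*D$.

Give every tensor product of elementary objects the structure transported from the $*$-product in the reverse order. By the Temperley–Lieb description of $\operatorname{Rep}(\mathrm{SU}_q(2))$, the morphisms of $\mathcal C_i$ between such products are generated by $r$, $r^*$ and the identifications above. Hence they are morphisms of twists. Passing to direct sums and subobjects defines the structure on all of $\mathcal C_i$, with the properties (i)–(iii). ⊠

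*Proof of Theorem 4.1.* Give $U$ the unitaries of Proposition 4.4 on every panel. It remains to check (T1) on a $J$-residue $S$ of rank two. We show that it holds for every $U\in\mathcal C_J$.

For elementary $U$ it follows from Lemma 4.3, because (4.1) is a coboundary on $S$. By Proposition 4.4(iii) it passes to tensor products, and by (ii) to direct sums and subobjects. So every $U\in\mathcal C$ is a twist on $\Delta$, and $\Phi_U$ is the required functor. ⊠

## 5 Minimal actions

### 5.1 The intersection of the boundaries

We first show that the glued copies of the boundary have only constants in common. A vector $v\in V(0)$ is regarded as a morphism $\mathbb 1\to V$ in $\mathcal T$.

**Lemma 5.1.** *If $V\in\mathcal C$ is irreducible and nontrivial, then $\bigcap_{f\in\Delta}E_f(V(0))=0$ in $\operatorname{Hom}(m_o,V\otimes m_o)$.*

*Proof.* Suppose that $E_f(v_f)$ does not depend on $f$, and let $\pi$ be an $i$-panel. By Lemma 3.8 the functor $\mathcal M_\pi\to\mathcal M$ is faithful, so we can work in $\mathcal M_\pi$.

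Consider a summand of $V$ in $\mathcal C_i$ that is irreducible, has dimension $2s+1>1$ and contains the weight zero. Up to a character, embed it in $D^{\otimes2s}$, and let $v\neq0$ span its zero weight space. The vector $v$ is orthogonal to $r$ in any two adjacent positions. So its coefficient $a$ at $e_-^{\otimes s}\otimes e_+^{\otimes s}$ is nonzero, and its coefficient at $e_+^{\otimes s}\otimes e_-^{\otimes s}$ is $q^{s^2}a$.

Put $Z_g:=E_g(p^{\otimes s})$. Let $g\neq f$. By Lemma 3.7(ii), the range of $Z_g$ does not occur in $E_f(\nu)$ for any weight $\nu$ of $D^{\otimes s}$ other than the lowest. Hence $Z_g\leq E_f((1-p)^{\otimes s})$. Therefore
$$\|(\iota\otimes Z_f)E_f(v)\|=|a|,\qquad\|(\iota\otimes Z_g)E_f(v)\|\leq q^{s^2}|a|.$$
So $E_f(v)$ and $E_g(v)$ are not proportional, and $v_f$ has no component in this summand.

It follows that $v_f$ is invariant under the quantum $\mathfrak{sl}_2$ of every simple root. Hence $v_f=0$. ⊠

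### 5.2 The construction

Let $U:=\mathbb 1\oplus\bigoplus_{i}V_{\omega_i}$, where the $\omega_i$ are the fundamental weights. This object is self-conjugate and generates $\mathcal C$. Put $\Phi:=\Phi_U$ and $Y_n:=\Phi^n(m_o)$.

The objects $\Phi(m_x)$ and $U\otimes m_x$ are isomorphic. So the multiplicity $\Gamma(x,y)$ of $m_y$ in $\Phi(m_x)$ defines a symmetric irreducible matrix with positive diagonal. By Lemma 3.8, the numbers $\Gamma(x,y)d_y/(d_Ud_x)$ are the transition probabilities of a random walk on $\mathcal V$. This walk is aperiodic, and it is reversible with respect to the measure $(d_x^2)_x$, which is finite by (3.4). Hence
$$\mu_n(x):=\frac{\Gamma^n(o,x)\,d_x}{d_U^n}\longrightarrow\frac{d_x^2}{\sum_yd_y^2}>0\qquad(x\in\mathcal V).\tag{5.1}$$

Let $\operatorname{tr}$ be the trace on $\mathcal M$ with $\operatorname{tr}(\iota_m)=d(m)$. Then $\operatorname{tr}(\iota_V\otimes a)=d_V\operatorname{tr}(a)$ and $\operatorname{tr}\circ\,\Phi=d_U\operatorname{tr}$. So the algebras $N_n:=\operatorname{End}(Y_n)$ form an inductive system under $\Phi$, with compatible tracial states $d_U^{-n}\operatorname{tr}$. Let $\psi$ be the resulting trace and $N$ the von Neumann algebra generated in its GNS representation.

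By the duality of [DCY13, Nes14], the pair $(\mathcal M,Y_n)$ defines a unital $G_q$-C$^*$-algebra $B_n$ with fixed point algebra $N_n$. Its regular subalgebra is
$$\bigoplus_{V\in\operatorname{Irr}(\mathcal C)}\bar V\otimes\operatorname{Hom}(Y_n,V\otimes Y_n).$$
An element $a\in N_n$ acts on the second factor by $\eta\mapsto(\iota\otimes a)\eta$ from the left and by $\eta\mapsto\eta a$ from the right. The functor $\Phi$ induces equivariant embeddings $B_n\to B_{n+1}$.

Let $B$ be the inductive limit. Extend $\psi$ to an invariant state on $B$, and let $M$ be the von Neumann algebra generated in its GNS representation. The action of $G_q$ extends to $M$. The GNS space is $\bigoplus_V\bar V\otimes\mathcal H_V$, where $\mathcal H_V$ is the completion of $\bigcup_n\operatorname{Hom}(Y_n,V\otimes Y_n)$ in the norm $\|\eta\|_2=\psi(\eta^*\eta)^{1/2}$.

For $\eta$ in this union and $a\geq0$ we have $\psi(\eta^*(\iota\otimes a)\eta)\leq d_V\|\eta\|^2\psi(a)$. So $N$ acts normally on each $\mathcal H_V$, and the fixed point algebra of $M$ is $N$. The expectation onto $N$ is faithful, so $\psi$ is faithful on $M$.

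The next proof is a version of Ocneanu's compactness argument for infinite graphs (cf. [EK98, Sch90]).

**Proposition 5.2.** *Let $V$ be irreducible and let $\eta\in\mathcal H_V$ be $N$-central. Then $\eta=0$ if $V$ is nontrivial, and $\eta$ is a scalar if $V$ is trivial.*

*Proof.* Let $\eta_n$ be the orthogonal projection of $\eta$ onto $\operatorname{Hom}(Y_n,V\otimes Y_n)$. It is $N_n$-central. So for an isometry $u\colon m_x\to Y_n$, the morphism $\eta_n(x):=(\iota\otimes u^*)\eta_nu$ does not depend on $u$, and
$$\sum_x\mu_n(x)\|\eta_n(x)\|^2=\|\eta_n\|_2^2\leq\|\eta\|_2^2 .$$
By (5.1), for each $x$ the sequence $\eta_n(x)$ is defined for large $n$ and is bounded.

For every isometry $v\colon m_y\to\Phi^k(m_x)$ we claim that
$$\eta_{n+k}(y)-(\iota\otimes v^*)\,\Phi^k(\eta_n(x))\,v\longrightarrow0\qquad(n\to\infty).\tag{5.2}$$
Let $u$ run over an orthonormal basis of $\operatorname{Hom}(m_x,Y_n)$. Each isometry $\Phi^k(u)v$ compresses $\eta_{n+k}-\Phi^k(\eta_n)$ to the left side of (5.2). The ranges of these isometries are orthogonal and have total trace $\mu_n(x)d_y/(d_U^kd_x)$, which is bounded away from zero for large $n$. Since $\|\eta_{n+k}-\Phi^k(\eta_n)\|_2\to0$, the claim follows.

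Let $V$ be nontrivial and fix $f\in\Delta$. Choose a dominant $\lambda$ such that $\lambda+\kappa$ is dominant for every weight $\kappa$ of $V$, and put $x=[f,\lambda]$. By Theorem 3.3 we have $\eta_n(x)=E_f(v_n\otimes\iota_\lambda)$ for some $v_n\in V(0)$.

Choose $k$ such that $-\lambda$ is a weight of $U^{\otimes k}$. Apply (5.2) with $y=o$ and $v=E_f(j)$, where $j\colon\mathbb 1\to\lambda\otimes U^{\otimes k}$ is an isometry in $\mathcal T$. By Theorem 4.1 this gives $\eta_{n+k}(o)-E_f(v_n)\to0$.

So every limit point of $(\eta_n(o))_n$ lies in $E_f(V(0))$ for all $f$. Lemma 5.1 shows that $\eta_n(o)\to0$. Now (5.2) with $x=o$ gives $\eta_n(y)\to0$ for all $y$.

For a finite set $A\subset\mathcal V$, let $z_n\in N_n$ be the central projection corresponding to $A$. Then $\|\eta_nz_n\|_2\to0$, and so $\|\eta z_n\|_2\to0$. By (5.1), $\lim_n\psi(1-z_n)$ is arbitrarily small for large $A$. Since $\|\eta z\|_2\to0$ as the trace of a projection $z$ tends to zero, we conclude that $\eta=0$.

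If $V$ is trivial, (5.2) with $x=o$ gives $\eta_n(y)-\eta_n(o)\to0$ for all $y$. Pass to a subsequence along which $\eta_n(o)$ converges to a scalar $c$. The previous paragraph, applied to $\eta-c$, gives $\eta=c$. ⊠

*Proof of Theorem 1.1.* The spectral components of an element of $N'\cap M$ are $N$-central vectors. So $N'\cap M=\mathbb C$ by Proposition 5.2, and both $M$ and $N$ are factors. The factor $N$ is hyperfinite, tracial and infinite dimensional, so it is the hyperfinite $\mathrm{II}_1$ factor.

For each $V$ and large $n$, the object $Y_n$ contains $m_o$ and all constituents of $V\otimes m_o$. Hence every spectral subspace is nonzero, and the action is faithful.

Finally, $G_q$ is coamenable [NT13, §2.7] and the fixed point algebra of $B$ is AF. By [DLRZ02], a C$^*$-algebra with an action of a coamenable compact quantum group is nuclear if its fixed point algebra is. So $B$ is nuclear and $M$ is injective. ⊠

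**Remark 5.3.** As for any minimal action, the spectral bimodules realize $\operatorname{Rep}(G_q)$ as a full subcategory of the bimodules over the fixed point algebra. So for $G$ and $q$ as in Theorem 1.1, every nontrivial irreducible $V$ gives an irreducible hyperfinite subfactor of index $d_V^2$ whose standard invariant is that of $V$. In rank at least two, $\operatorname{Rep}(G_q)$ has property (T) [Ara16, PV15].
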